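# $\omega_2\to(\omega_2,\alpha)^2$ WITHOUT THE CONTINUUM HYPOTHESIS

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a measurable cardinal we obtain a model in which $2^{\aleph_0}=\aleph_2$ and $\omega_2\to(\omega_2,\alpha)^2$ for every $\alpha<\omega_1$. Martin's axiom for $\sigma$-linked forcing holds there, so $\mathfrak b=\aleph_2$ and $\mathfrak b\to(\mathfrak b,\alpha)^2$. The successor of any regular uncountable cardinal below the measurable can replace $\aleph_2$. For the statement about $\mathfrak b$, at least a weakly compact cardinal is needed.

## §0 Introduction

Erdős and Rado [ER56] proved $\kappa\to(\kappa,\omega+1)^2$ for every regular uncountable $\kappa$. Whether $\omega+1$ can be increased depends on the position of $\kappa$ relative to the continuum. Under CH they have $\omega_2\to(\omega_2,\omega_1)^2$. For $\aleph_1\le\kappa\le2^{\aleph_0}$, Sierpiński's colouring [Si33] excludes $\omega_1$, so the most one can ask for is

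$$(\ast)_\kappa\qquad\kappa\to(\kappa,\alpha)^2\ \text{ for all }\alpha<\omega_1 .$$

Already the case $\alpha=\omega+2$ fails in each of the following situations:

- $\kappa=2^{\aleph_0}=\aleph_1$ (Hajnal [Ha60]), or just $\kappa=\mathfrak b=\aleph_1$ (Todorcevic [To89]);
- $\kappa=2^{\aleph_0}=\aleph_2$ and Martin's axiom holds (Laver [La75]);
- $\kappa=\lambda^+\le2^{\aleph_0}$ and there is a $\kappa$-Suslin tree (Raghavan and Todorcevic [RT18]).

In the other direction, $(\ast)_{\omega_1}$ is consistent [To83]. Kunen proved $(\ast)_\kappa$ for real-valued measurable $\kappa$. Todorcevic [To86] obtained it for $\kappa=2^{\aleph_0}$ from a weakly compact cardinal, and Raghavan and Todorcevic [RT18] obtained it for $\kappa=\mathfrak b$, again from a large cardinal. These last three results are the closest to ours, and in them $\kappa$ is weakly inaccessible. As far as we know, it was open whether $\omega_2\to(\omega_2,\omega+2)^2$ implies CH.

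Parts of our argument resemble the method by which Shelah [Sh546] forces square bracket relations at the continuum (for its recent continuation see [Sh1258]). No theorem of those papers is assumed.

### Preliminaries

**0.A.** In a forcing notion, $p\le q$ means that $q$ is stronger. $Q$ is *$\lambda$-complete* if every increasing sequence of length $<\lambda$ has an upper bound. $Q$ is *$\sigma$-linked* if there is $h:Q\to\omega$ such that any two conditions with the same value are compatible. MA($\sigma$-linked) is Martin's axiom for these forcing notions and fewer than $2^{\aleph_0}$ dense sets. It implies that $\mathfrak p$, $\mathfrak b$ and the additivity of Lebesgue measure all equal $2^{\aleph_0}$.

**0.B.** $\mathcal H(\chi)$ is the family of sets of hereditary cardinality $<\chi$, regarded as an $\in$-structure. We often use that a countable member of $N\prec\mathcal H(\chi)$ is a subset of $N$.

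**0.C.** A *normal ideal* $I$ on a regular uncountable $\kappa$ is proper, $\kappa$-complete, contains the bounded sets and is closed under diagonal unions. The members of $I^+=\mathcal P(\kappa)\setminus I$ are called *positive*. They are stationary.

**0.1 Definition.** For $1\le n<\omega$, the relation $\kappa\to(\kappa,(\alpha)_n)^2$ says that every $c:[\kappa]^2\to\{0,\dots,n\}$ has a homogeneous set of order type $\kappa$ in colour $0$, or one of order type $\alpha$ in some other colour. For $n=1$ we write $\kappa\to(\kappa,\alpha)^2$. We write $\kappa\to(\mathrm{stat},(\alpha)_n)^2$ if the set in colour $0$ is required to be stationary.

The results quoted above leave the following questions.

**A Question.** (1) Is $(\ast)_{\omega_2}$, or at least $\omega_2\to(\omega_2,\omega+2)^2$, consistent with $2^{\aleph_0}=\aleph_2$? Yes, by 1.9.

(2) Is it consistent with $\mathfrak b=\aleph_2$, or does the theorem on $\mathfrak b=\aleph_1$ lift by one cardinal? It is consistent, again by 1.9.

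(3) Does $(\ast)_{\omega_2}$ put any bound on the continuum? No, by 1.10.

**B Question.** (1) What is the consistency strength in A(2)? By 1.9 and 1.13 it lies between a weakly compact and a measurable cardinal. We do not determine it.

(2) Can $(\ast)_{\omega_1}$ and $(\ast)_{\omega_2}$ hold together? This is not settled here.

## §1

In [Sh546] a measurable cardinal is turned into a power $2^\mu$ by an iteration, and the main step is to copy and amalgamate. Conditions controlling the colours at one point are copied to another point. A relative form of the chain condition then shows that two conditions with the same labels have a common bound, over any common bound of their restrictions. Two steps of our proof resemble this scheme. The amalgamation is 1.4, and in 1.8 every new point of the homogeneous set is a copy of a point chosen earlier.

The forcing of [Sh546] collapses no cardinals. Here the measurable must become a successor, and the collapses destroy the chain condition that the scheme needs. We ask for amalgamation only between a condition and its copies inside one countable model (1.6). To obtain this, we let a Cohen real from outside the model choose the collapsing part of a master condition. Any one condition decides only finitely much of that real, so there is always room for one more copy.

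Iterations with two kinds of support, and their analysis by an order on terms, go back to Mitchell [Mi72] and Abraham [Ab83]; see also [To83]. Definition 1.6 is related to Mitchell's strongly generic conditions [Mi06] and to the Y-properness of Chodounský and Zapletal [CZ15].

Throughout, $\lambda$ is a regular uncountable cardinal.

**1.1 Definition.** $\mathcal K_\lambda$ is the class of iterations $\bar Q=\langle P_\beta,\dot Q_\xi:\beta\le\gamma,\ \xi<\gamma\rangle$, given with a partition $\gamma=L\cup C$ and names $\dot h_\xi$ for $\xi\in L$, such that:

(a) $P_\beta$ consists of the functions $p$ with $\operatorname{Dom}(p)\in[\beta]^{<\lambda}$ and $\operatorname{Dom}(p)\cap L$ finite, where each $p(\xi)$ is a $P_\xi$-name and $\Vdash_{P_\xi}p(\xi)\in\dot Q_\xi$;

(b) $p\le q$ iff $\operatorname{Dom}(p)\subseteq\operatorname{Dom}(q)$ and $q{\restriction}\xi\Vdash p(\xi)\le q(\xi)$ for all $\xi\in\operatorname{Dom}(p)$;

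(c) for $\xi\in L$, it is forced that $\dot h_\xi$ witnesses that $\dot Q_\xi$ is $\sigma$-linked;

(d) for $\xi\in C$, it is forced that $\dot Q_\xi$ is $\lambda$-complete.

In (a) we use one name of least rank from each class of names forced to be equal. As usual, $P_\beta$ is a complete subforcing of $P_\gamma$: if $p{\restriction}\beta\le s\in P_\beta$, then $s\cup p{\restriction}[\beta,\gamma)$ is above $s$ and $p$.

In 1.2–1.5 we fix $\bar Q\in\mathcal K_\lambda$ of length $\gamma$.

**1.2 Definition.** 1) A condition $p$ is *determined* if $p{\restriction}\xi$ decides $\dot h_\xi(p(\xi))$ for every $\xi\in\operatorname{Dom}(p)\cap L$. Its *trace* $\operatorname{tr}(p)$ is the finite function sending each such $\xi$ to the decided value.

2) A condition $t$ is *pure* if $\operatorname{Dom}(t)\subseteq C$. For pure $t,t'$, let $t\le_{\rm pr}t'$ mean that $\operatorname{Dom}(t)\subseteq\operatorname{Dom}(t')$ and $\Vdash_{P_\xi}t(\xi)\le t'(\xi)$ for all $\xi\in\operatorname{Dom}(t)$. This implies $t\le t'$.

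3) A pure $t$ *represents $p$ from $\delta$ on* if $\operatorname{Dom}(t)=(\operatorname{Dom}(p)\cap C)\setminus\delta$ and $p{\restriction}\xi\Vdash t(\xi)=p(\xi)$ for all $\xi\in\operatorname{Dom}(t)$.

**1.3 Claim.** 1) The determined conditions are dense.

2) The order $\le_{\rm pr}$ is $\lambda$-complete.

3) If $t$ is pure, $\operatorname{Dom}(t)\cap\delta=\emptyset$ and $t\le p$, then some $t'\ge_{\rm pr}t$ represents $p$ from $\delta$ on.

*Proof.* 1) Use induction on $\gamma$. If $\operatorname{Dom}(p)\cap L$ is empty, then $p$ is determined. Otherwise let $\xi$ be its maximum. By the induction hypothesis there is a determined $s\ge p{\restriction}\xi$ in $P_\xi$ deciding $\dot h_\xi(p(\xi))$. Then $s\cup p{\restriction}[\xi,\gamma)$ is determined.

2) Take the union of the domains, and at each coordinate take a name for an upper bound.

3) Let $\xi\in(\operatorname{Dom}(p)\cap C)\setminus\delta$. If $\xi\notin\operatorname{Dom}(t)$, put $t'(\xi)=p(\xi)$. Otherwise let $t'(\xi)$ be a name which equals $p(\xi)$ if $t(\xi)\le p(\xi)$, and equals $t(\xi)$ if not. $\square_{1.3}$

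**1.4 Claim.** Assume that $\delta\le\gamma$ and:

(a) $p,p'$ are determined, and their traces agree where both are defined;

(b) some $t'\le p$ represents $p'$ from $\delta$ on;

(c) $s\in P_\delta$ is above $p{\restriction}\delta$ and $p'{\restriction}\delta$.

Then $p,p'$ have a common upper bound $q$ with $q{\restriction}\delta=s$.

*Proof.* Let $q{\restriction}\delta=s$. For $\xi\ge\delta$ in exactly one of the two domains, copy the value given there. For $\xi\ge\delta$ in both domains, put $q(\xi)=p(\xi)$ if $\xi\in C$. If $\xi\in L$, let $q(\xi)$ name a common upper bound of $p(\xi),p'(\xi)$ when there is one, and $p(\xi)$ otherwise.

We check by induction on $\xi\ge\delta$ that $q{\restriction}\xi$ is above $p{\restriction}\xi$ and $p'{\restriction}\xi$. Only the step past a common coordinate $\xi$ needs an argument. If $\xi\in L$, then by (a) $q{\restriction}\xi$ forces $\dot h_\xi(p(\xi))=\dot h_\xi(p'(\xi))$, so it forces that a common bound exists. If $\xi\in C$, then by (b) it forces $p'(\xi)=t'(\xi)\le p(\xi)$. $\square_{1.4}$

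**1.5 Claim.** 1) If $t$ is pure and $\dot\sigma$ names an ordinal, then there are $t'\ge_{\rm pr}t$ and a countable set $a$ with $t'\Vdash\dot\sigma\in a$.

2) $P_\gamma$ is proper and preserves all cardinals $\le\lambda$.

*Proof.* 1) Suppose not. For $i<\omega_1$ we choose $\le_{\rm pr}$-increasing conditions $t_i$, determined conditions $p_i$ and distinct ordinals $o_i$. Start with $t_0=t$, and use 1.3(2) at limits. Since $t_i$ does not force $\dot\sigma\in\{o_k:k<i\}$, some determined $p_i\ge t_i$ forces a new value $o_i$. Let $t_{i+1}\ge_{\rm pr}t_i$ represent $p_i$ from $0$ on.

By the $\Delta$-system lemma there are $k<i$ such that $\operatorname{tr}(p_k)$ and $\operatorname{tr}(p_i)$ agree where both are defined. Also $t_{k+1}\le p_i$. By 1.4, $p_k$ and $p_i$ are compatible, although they force different values of $\dot\sigma$.

2) Note that if $p{\restriction}C\le_{\rm pr}t$, then $(p{\restriction}L)\cup t$ is above both $p$ and $t$. So, by part 1) and 1.3(2), given $p$ and names of ordinals $\dot\sigma_i$ for $i<\nu$, where $\nu<\lambda$, there are countable sets $a_i$ and an extension of $p$ forcing $\dot\sigma_i\in a_i$ for all $i$. Hence regular uncountable cardinals $\le\lambda$ stay regular.

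For properness let $N\prec\mathcal H(\chi)$ be countable with $\bar Q,p\in N$. List the names of ordinals in $N$ as $\dot\sigma_n$ ($n<\omega$). Choose $p{\restriction}C=t_0\le_{\rm pr}t_1\le_{\rm pr}\cdots$ in $N$ and countable $a_n\in N$ with $t_{n+1}\Vdash\dot\sigma_n\in a_n$. If $t$ is a $\le_{\rm pr}$-upper bound of the $t_n$, then $(p{\restriction}L)\cup t$ is an $N$-generic extension of $p$. $\square_{1.5}$

We now isolate the property of an ideal that yields the partition relation.

**1.6 Definition.** Let $I$ be a normal ideal on $\kappa$.

1) A set $Y\subseteq\kappa$ is *linked over* $N$ if for every positive $Z\subseteq Y$ there is $\tau\in N$, $\tau\subseteq\mathcal P(\kappa)$, such that

$$Z\in\tau\qquad\text{and}\qquad Z\cap B\in I^+\ \text{ for every }B\in\tau\cap N .$$

We call such a $\tau$ a *label* of $Z$ over $N$. The set $Z$ need not belong to $N$.

2) $I$ is *locally linked* if for every $X\in I^+$, every large enough regular $\chi$ and every $w\in\mathcal H(\chi)$, there are a countable $N\prec\mathcal H(\chi)$ with $w\in N$ and a positive $Y\subseteq X$ which is linked over $N$.

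**1.7 Observation.** A subset of a set linked over $N$ is linked over $N$. Whether $Y$ is linked over $N$ depends only on $N\cap\mathcal P(\kappa)$ and $N\cap\mathcal P(\mathcal P(\kappa))$.

**1.8 Lemma.** Let $I$ be a locally linked normal ideal on $\kappa$.

1) If $X\in I^+$ and $E\subseteq[X]^2$, then either some positive subset of $X$ contains no pair from $E$, or for every $\alpha<\omega_1$ there is $H\subseteq X$ of order type $\alpha$ with $[H]^2\subseteq E$.

2) $\kappa\to(\mathrm{stat},(\alpha)_n)^2$ for all $\alpha<\omega_1$ and $1\le n<\omega$.

*Proof.* Part 2) follows by applying part 1) to the colours $1,\dots,n$ in turn, each time inside the positive set obtained before. For part 1), assume that the first alternative fails and fix $\alpha<\omega_1$. Write $E(x)=\{y>x:\{x,y\}\in E\}$.

*Stage A: Approximations.* First we have:

$(\ast)_1$ If $Z\subseteq X$ is positive, then $Z'=\{x\in Z:E(x)\cap Z\in I\}$ belongs to $I$.

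Indeed, $\bigcup_{x\in Z'}(E(x)\cap Z)$ is a diagonal union of members of $I$. Removing it from $Z'$ leaves a set containing no pair from $E$, and this set is in $I$ by our assumption.

Choose large regular cardinals $\chi_\xi$ for $\xi\le\alpha$, with $\mathcal P(\mathcal P(\kappa))\in\mathcal H(\chi_0)$ and $2^{\chi_\xi}<\chi_\eta$ for $\xi<\eta$. Let $w_\xi=(I,X,E,\langle\chi_\zeta:\zeta<\xi\rangle)$.

An *approximation* on a finite set $u\subseteq\alpha+1$ is a sequence $\langle N_\xi,M_\xi,x_\xi:\xi\in u\rangle$ such that for $\xi,\eta\in u$:

(a) $N_\xi,M_\xi$ are countable elementary submodels of $\mathcal H(\chi_\xi)$, and $w_\xi\in N_\xi\in M_\xi$;

(b) if $\xi<\eta$, then $N_\xi,M_\xi,x_\xi\in N_\eta$;

(c) $x_\xi\in X\setminus\bigcup(I\cap M_\xi)$;

(d) if $\xi\le\eta$, then $x_\eta\in Y_{\xi,\eta}$ for some $Y_{\xi,\eta}\in M_\eta$ which is linked over $N_\xi$;

(e) if $\xi<\eta$, then $x_\eta\in E(x_\xi)$.

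By (c), every subset of $\kappa$ that belongs to $M_\xi$ and contains $x_\xi$ is positive.

There is an approximation on $\{\alpha\}$. Take $N_\alpha$ and $Y\subseteq X$ from 1.6(2), take $M_\alpha$ containing both, and pick $x_\alpha\in Y\setminus\bigcup(I\cap M_\alpha)$. We shall prove:

$(\ast)_2$ If $\alpha\in u$ and $\zeta\in\alpha\setminus u$, then every approximation on $u$ extends to one on $u\cup\{\zeta\}$.

This suffices. Since $\alpha$ is countable, we can add its members one at a time in at most $\omega$ steps. By (e), the resulting sequence $\langle x_\xi:\xi<\alpha\rangle$ is increasing and all its pairs are in $E$.

*Stage B: The candidates.* Fix an approximation on $u$, sets $Y_{\xi,\eta}$ as in (d), and $\zeta$ as in $(\ast)_2$. List the members of $u$ above $\zeta$ as $\eta_0<\dots<\eta_k$. Put $N=N_{\eta_0}$ and $y_\ell=x_{\eta_\ell}$.

Let $\mathcal A$ be the set of tuples $(N',M',x',B_0,\dots,B_k)$ such that:

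(i) placing $(N',M',x')$ at the index $\zeta$ extends the given approximation on $u\cap\zeta$ to an approximation on $(u\cap\zeta)\cup\{\zeta\}$;

(ii) for each $\ell\le k$, the set $B_\ell$ is linked over $N'$ and $B_\ell\subseteq E(x')$.

The ordinal $\eta_0$ is a countable member of $N$, so $\zeta$, $w_\zeta$ and $\mathcal H(\chi_\zeta)$ belong to $N$. By (b), so does the approximation on $u\cap\zeta$. Hence $\mathcal A\in N$.

For $\ell\le k+1$, call a tuple *$\ell$-good* if $y_m\in B_m$ for all $m<\ell$. If $\mathcal A\cap N$ has a $(k+1)$-good member, then its $(N',M',x')$ proves $(\ast)_2$. Clause (b) holds because the tuple is in $N$. Clauses (d) and (e) for the pair $\zeta,\eta_\ell$ hold because of $B_\ell$, which belongs to $N\subseteq M_{\eta_\ell}$.

So assume toward a contradiction that $\mathcal A\cap N$ has no $(k+1)$-good member.

*Stage C: Labelling the upper points.* By downward induction on $\ell=k+1,\dots,1$ we define $\mathcal A_\ell\in N$ such that

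$(\ast)_3$ $\mathcal A_\ell\cap N$ has no $\ell$-good member.

Let $\mathcal A_{k+1}=\mathcal A$. Suppose that $1\le\ell\le k$ and $\mathcal A_{\ell+1}$ is defined. Let $D_\ell$ be the union of the coordinates $B_\ell$ of all the $\ell$-good members of $\mathcal A_{\ell+1}\cap N$. By $(\ast)_3$ for $\ell+1$ we have $y_\ell\notin D_\ell$. The set $D_\ell$ is defined from $\mathcal A_{\ell+1},N,y_0,\dots,y_{\ell-1}$, so it belongs to $M_{\eta_\ell}$. Therefore

$$Z_\ell=\bigl(Y_{\eta_0,\eta_\ell}\cap E(y_0)\bigr)\setminus D_\ell$$

belongs to $M_{\eta_\ell}$ and contains $y_\ell$. So it is positive, and it has a label $\tau_\ell$ over $N$. Let $\mathcal A_\ell$ consist of the members of $\mathcal A_{\ell+1}$ with $B_\ell\in\tau_\ell$. Then $\mathcal A_\ell\in N$.

An $\ell$-good member of $\mathcal A_\ell\cap N$ would have $B_\ell\in\tau_\ell\cap N$ and $B_\ell\subseteq D_\ell$. Then $B_\ell\cap Z_\ell=\emptyset$, contrary to the definition of a label. So $(\ast)_3$ holds for $\ell$.

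At the end, $\mathcal A_1$ is the set of members of $\mathcal A$ with $B_\ell\in\tau_\ell$ for $1\le\ell\le k$.

*Stage D: Copying $y_0$.* Let $D_0$ be the union of the coordinates $B_0$ of the members of $\mathcal A_1\cap N$. Then $D_0\in M_{\eta_0}$, and $y_0\notin D_0$ by $(\ast)_3$. Let $Z$ be the set of $x\in(X\cap Y_{\eta_0,\eta_0})\setminus D_0$ such that:

($\alpha$) $x\in Y_{\xi,\eta_0}\cap E(x_\xi)$ for all $\xi\in u\cap\zeta$;

($\beta$) for each $1\le\ell\le k$, some $B\in\tau_\ell$ is linked over $N$ and is included in $E(x)$.

All the parameters belong to $M_{\eta_0}$, so $Z\in M_{\eta_0}$. Also $y_0\in Z$, with the sets $Z_\ell$ witnessing ($\beta$). Hence $Z$ is positive.

Let $N'=N\cap\mathcal H(\chi_\zeta)$. This is a countable elementary submodel of $\mathcal H(\chi_\zeta)$ containing $w_\zeta$ and the approximation on $u\cap\zeta$. By 1.7, the same sets are linked over $N'$ as over $N$. Choose a countable $M'\prec\mathcal H(\chi_\zeta)$ with $N',Z\in M'$. By $(\ast)_1$ there is

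$$x'\in Z\setminus\bigcup(I\cap M')\quad\text{such that}\quad Z_0=E(x')\cap Z\ \text{ is positive.}$$

Let $\tau_0$ be a label of $Z_0$ over $N$, and let $B_1,\dots,B_k$ witness ($\beta$) for $x'$.

The tuple $(N',M',x',Z_0,B_1,\dots,B_k)$ belongs to $\mathcal A_1$. In requirement (i), clauses (a)–(c) hold by our choices and (e) holds by ($\alpha$). Clause (d) is witnessed by $Z\in M'$, which is linked over $N'$ and over each $N_\xi$ with $\xi\in u\cap\zeta$. Requirement (ii) and the conditions $B_\ell\in\tau_\ell$ hold by ($\beta$) and the definition of $Z_0$.

Thus $\mathcal A_1$ has a member whose coordinate $B_0$ lies in $\tau_0$. Since $\mathcal A_1,\tau_0\in N$, it has such a member in $N$. For that member, $B_0$ meets $Z_0$ because $B_0\in\tau_0\cap N$. But $B_0\subseteq D_0$ and $Z_0\cap D_0=\emptyset$. This contradiction proves $(\ast)_2$. $\square_{1.8}$

**1.9 Theorem.** Suppose that $\aleph_0<\lambda=\operatorname{cf}(\lambda)<\kappa$ and $\kappa$ is measurable. Then there is a proper $\kappa$-c.c. forcing notion $P$ of cardinality $\kappa$, preserving the cardinals $\le\lambda$, which forces:

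(a) $2^{\aleph_0}=\lambda^+=\kappa$ and MA($\sigma$-linked);

(b) $\kappa$ carries a locally linked normal ideal;

(c) $\lambda^+\to(\mathrm{stat},(\alpha)_n)^2$ for all $\alpha<\omega_1$ and $1\le n<\omega$.

In particular, for $\lambda=\aleph_1$ we get $\mathfrak p=\mathfrak b=2^{\aleph_0}=\aleph_2$ and $\omega_2\to(\omega_2,\alpha)^2$ for all $\alpha<\omega_1$.

**1.9A Remark.** We cannot allow $\lambda=\aleph_0$, by [Ha60], or $\alpha=\omega_1$, by [Si33]. For $\lambda=\aleph_1$ we cannot have full Martin's axiom, by [La75]. Nor can we have $n=\omega$: colour a pair from ${}^\omega2$ by one plus the first place where its members differ.

*Proof of 1.9.* Clause (c) follows from (a), (b) and 1.8.

*Stage A: The forcing.* We define $\bar Q\in\mathcal K_\lambda$ of length $\kappa$. There are three kinds of coordinates $\xi$.

1. If $\xi\in[\delta,\delta+\omega_1)$ for some inaccessible $\delta$, then $\xi\in L$ and $\dot Q_\xi$ is Cohen forcing $({}^{\omega>}\omega,\subseteq)$. Here $\dot h_\xi$ is a fixed one-to-one function from the ground model.
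2. For every other odd $\xi$, we let $\xi\in C$, and $\dot Q_\xi$ is the collapse $({}^{\lambda>}\xi,\subseteq)$ as computed in $V^{P_\xi}$.
3. For the remaining $\xi$, we let $\xi\in L$, and $(\dot Q_\xi,\dot h_\xi)$ is a $\sigma$-linked forcing notion on an ordinal $<\kappa$ together with a witness. By the usual bookkeeping, every name in $V_\kappa$ for such a pair, over any $P_\beta$ with $\beta<\kappa$, is used at cofinally many coordinates.

Let $P=P_\kappa$. Each $P_\beta$ with $\beta<\kappa$ belongs to $V_\kappa$, and $P$ is their union. If two conditions are equal on their common domain, their union is a common bound. So the $\Delta$-system lemma gives the $\kappa$-c.c. By 1.5, $P$ is proper and preserves the cardinals $\le\lambda$. The coordinates of the second kind make $\kappa=\lambda^+$. The Cohen reals and a count of names give $2^{\aleph_0}=\kappa$.

For MA($\sigma$-linked), passing to an elementary substructure reduces the problem to forcing notions on ordinals $\le\lambda$. By the $\kappa$-c.c., such a forcing notion, its witness and any $\lambda$ dense subsets appear at some stage before $\kappa$. A later coordinate of the third kind adds the required filter. This proves (a).

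*Stage B: The ideal.* Let $U$ be a normal measure on $\kappa$, and let $j:V\to M$ be the ultrapower embedding. In $M$ we have $j(\bar Q)\in\mathcal K_\lambda$. Write $P^*=j(P)$, $L^*=j(L)$ and $C^*=j(C)$. Whenever we apply 1.2–1.4 to $P^*$, we do so in $M$.

The first $\kappa$ steps of $j(\bar Q)$ give $P$, and $j(s)=s$ for $s\in P$. Since $\kappa$ is inaccessible in $M$, all the coordinates in $[\kappa,\kappa+\omega_1)$ are of the first kind.

In $V$ choose, for each $r\in P^*$, a function $f_r:\kappa\to P$ with $j(f_r)(\kappa)=r$. Let $G\subseteq P$ be generic over $V$. In $V[G]$ define

$$I=\{X\subseteq\kappa:X\cap S=\emptyset\text{ for some }S\in U\},$$

$$R=\{r\in P^*:r{\restriction}\kappa\in G\},\qquad X_r=\{x<\kappa:f_r(x)\in G\}.$$

By the $\kappa$-c.c. and the $\kappa$-completeness of $U$, any name for a member of $I$ is forced to be disjoint from one fixed member of $U$. Taking intersections and diagonal intersections in $V$, we see that $I$ is a normal ideal. We need three facts.

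$(\ast)_1$ If $r\le r'$ in $P^*$, then $X_{r'}\setminus X_r\in I$.

This follows from Łoś's theorem.

$(\ast)_2$ If $r\in R$, then $X_r\in I^+$.

Let $S\in U$ and $r{\restriction}\kappa\le s\in P$. Then $j(s)=s$ is compatible with $r$, so $s$ is compatible with $f_r(x)$ for some $x\in S$. Hence $r{\restriction}\kappa$ forces that $X_r$ meets $S$.

$(\ast)_3$ If $r_0\in P^*$ and $Z\subseteq X_{r_0}$ is positive, then there is a determined $r\in R$ with $r\ge r_0$ and $X_r\setminus Z\in I$.

Let $\dot Z$ name $Z$, and let $s\in P$ be any condition forcing that $\dot Z$ is a positive subset of $X_{r_0}$. The set of $x$ such that some extension of $s$ forces $x\in\dot Z$ belongs to $U$. For each such $x$, choose $f(x)$ above both $s$ and $f_{r_0}(x)$ and forcing $x\in\dot Z$. Let $r\ge j(f)(\kappa)$ be determined. Then $r\ge r_0$, $r{\restriction}\kappa\ge s$, and it is forced that $X_r\setminus\dot Z\in I$. By density, some $r$ obtained in this way has $r{\restriction}\kappa\in G$.

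We may take $f_\emptyset$ to be constantly $\emptyset$. Then $X_\emptyset=\kappa$, so $(\ast)_3$ with $r_0=\emptyset$ applies to every positive set.

*Stage C: A master condition chosen by a Cohen real.* In $V[G]$, let $X\in I^+$, a large regular $\chi$ and $w\in\mathcal H(\chi)$ be given. By $(\ast)_3$, fix $r_0\in R$ with $X_{r_0}\setminus X\in I$. Let $T$ be the set of pure conditions of $P^*$ whose domain is disjoint from $\kappa$.

Since $P$ is proper, $([T]^{\aleph_0})^V$ is stationary in $V[G]$. So there is a countable $N\prec\mathcal H(\chi)^{V[G]}$ with $N\cap T\in V$ which contains:

- $w$, $r_0$, $I$, $R$, $T$, $L^*$, $C^*$, the ordered set $P^*$ and $\langle X_r:r\in P^*\rangle$;
- the trace function of $P^*$, whose domain is the set of determined conditions;
- a function $(t,p)\mapsto t'$ as in 1.3(3), for $P^*$ and $\delta=\kappa$.

In $V$ choose conditions $t_\nu\in N\cap T$, for $\nu\in{}^{\omega>}\omega$, such that

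$$t_{\langle\rangle}=r_0{\restriction}(C^*\setminus\kappa),\qquad\{t_{\nu^\frown\langle n\rangle}:n<\omega\}=\{t\in N\cap T:t_\nu\le_{\rm pr}t\}.$$

This family belongs to $M$, because $M$ is closed under countable sequences in $V$.

Fix $\varepsilon\in[\kappa,\kappa+\omega_1)\setminus N$, and let $\dot\eta$ name the Cohen real added at $\varepsilon$. Let $a=\bigcup_\nu\operatorname{Dom}(t_\nu)$. Then $a\subseteq C^*$, $|a|<\lambda$, and every member of $a$ is above $\varepsilon$. For $\xi\in a$ it is forced that the sequence

$$\langle t_{\dot\eta\restriction n}(\xi):n<\omega,\ \xi\in\operatorname{Dom}(t_{\dot\eta\restriction n})\rangle$$

is increasing. Working in $M$, choose a $P^*_\xi$-name $t^*(\xi)$ for an upper bound of it.

Note that $\varepsilon\notin\operatorname{Dom}(r_0)$, since $\operatorname{Dom}(r_0)\cap L^*$ is a finite member of $N$. Define $r^*\in P^*$, with domain $\operatorname{Dom}(r_0)\cup a\cup\{\varepsilon\}$, by letting $r^*(\xi)=t^*(\xi)$ for $\xi\in a$, $r^*(\varepsilon)=\langle\rangle$, and $r^*(\xi)=r_0(\xi)$ elsewhere. Then $r_0\le r^*\in R$. Moreover:

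$(\ast)_4$ If $r\ge r^*$ and $r{\restriction}\varepsilon\Vdash r(\varepsilon)=\nu$, then $t_\nu\le r$.

Indeed, for $\xi\in\operatorname{Dom}(t_\nu)$ the condition $r{\restriction}\xi$ forces $\nu\subseteq\dot\eta$, and so it forces $t_\nu(\xi)\le t^*(\xi)\le r(\xi)$.

Put $Y=X\cap X_{r^*}$. By $(\ast)_1$ and $(\ast)_2$, $Y$ is positive.

*Stage D: $Y$ is linked over $N$.* Let $Z\subseteq Y$ be positive. By $(\ast)_3$, choose a determined $r\in R$ with $r\ge r^*$ and $X_r\setminus Z\in I$. Since $\dot h_\varepsilon$ is a fixed one-to-one function, $r{\restriction}\varepsilon$ forces a value $\nu$ to $r(\varepsilon)$. Let $e=\operatorname{tr}(r){\restriction}N$. This is a finite subset of $N$, so $e\in N$. Define

$$\tau=\{B\subseteq\kappa:\text{ for some determined }r'\in R,\ \ t_\nu\le r',\ \ e\subseteq\operatorname{tr}(r')\ \text{ and }\ X_{r'}\setminus B\in I\}.$$

Then $\tau\in N$. By $(\ast)_4$, $r$ witnesses that $Z\in\tau$.

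Let $B\in\tau\cap N$, and take a witness $r'\in N$. There is $t'\in N\cap T$ with $t_\nu\le_{\rm pr}t'$ which represents $r'$ from $\kappa$ on. So $t'=t_{\nu^\frown\langle n\rangle}$ for some $n$. Let $r_1$ be obtained from $r$ by changing the value at $\varepsilon$ to $\nu^\frown\langle n\rangle$. Then $r_1\ge r$, $r_1$ is determined, and its trace differs from that of $r$ only at $\varepsilon$.

We check the assumptions of 1.4 for $p=r_1$, $p'=r'$ and $\delta=\kappa$.

(a) The domain of $\operatorname{tr}(r')$ is included in $N$, and $\varepsilon\notin N$. So wherever both traces are defined, both agree with $e$.

(b) By $(\ast)_4$, $t'\le r_1$.

(c) Both $r_1{\restriction}\kappa$ and $r'{\restriction}\kappa$ belong to $G$, so they have a common bound $s\in G$.

Thus $r_1$ and $r'$ have a common upper bound $q\in R$. By $(\ast)_1$, $X_q\setminus(Z\cap B)\in I$, and by $(\ast)_2$, $X_q$ is positive. So $Z\cap B$ is positive, and $\tau$ is a label of $Z$ over $N$. This proves clause (b) of the theorem. $\square_{1.9}$

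**1.10 Theorem.** If $I$ is a locally linked normal ideal on $\kappa$, then after adding any number of Cohen reals it generates a locally linked normal ideal. Hence 1.9(c) is also consistent with $2^{\aleph_0}$ arbitrarily large above $\lambda^+$.

*Proof.* Call the ground model $W$. Let $g$ be a generic filter for the finite partial functions from an infinite cardinal $\theta$ to $2$. Let $J$ be the ideal generated by $I$ in $W[g]$. It is normal by the c.c.c.

A *family with root $p$* is a sequence of conditions $\bar p=\langle p_x:x\in A\rangle\in W$ such that $A\in I^+$, each $p_x$ extends $p$, and $\{x\in A:\xi\in\operatorname{Dom}(p_x)\}\in I$ for every $\xi\notin\operatorname{Dom}(p)$. Its restriction to a positive subset of $A$ from $W$ is a family with the same root. Put $X(\bar p)=\{x\in A:p_x\in g\}$.

If $p\in g$, then $X(\bar p)\in J^+$. This holds by density, because each extension of $p$ is compatible with $p_x$ for all $x\in A$ outside a set in $I$.

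Conversely, every $Z\in J^+$ includes some $X(\bar p)$ whose root is in $g$ and whose conditions all have the same size. To see this, let $s\Vdash\dot Z\in J^+$. For an $I$-positive set of $x$ we can choose $p_x\supseteq s$ forcing $x\in\dot Z$, all of the same size. Take $p\supseteq s$ maximal such that $A=\{x:p\subseteq p_x\}$ is positive. Then $\langle p_x:x\in A\rangle$ has root $p$, and we finish by density.

Now let $X\in J^+$, a large $\chi$ and $w$ be given. Choose a family on a set $A_0$, with root in $g$, whose associated set is included in $X$. In $W$, choose a countable $N\prec\mathcal H(\chi)$ containing $I$, $\theta$ and a name for $w$, and a positive $Y\subseteq A_0$ linked over $N$. Then $X\cap Y\in J^+$, $w\in N[g]\prec\mathcal H(\chi)^{W[g]}$, and $N[g]\cap W=N$. It is enough to show that $Y$ is linked over $N[g]$ with respect to $J$.

Let $Z\subseteq Y$ be $J$-positive. Take a family $\bar p$ on a set $A\subseteq Y$, with root in $g$, such that $X(\bar p)\subseteq Z$. Shrinking $A$, we may write $p_x=\{(f_i(x),k_i):i<n\}$, where $f_i:\kappa\to\theta$ and $k_i<2$. Shrinking at most $n$ more times, and changing the $f_i$ outside $A$, we get $v\subseteq n$ such that:

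- $f_i\in N$ for $i\in v$;
- $\{x\in A:f_i(x)=f(x)\}\in I$ whenever $i\notin v$ and $f\in N\cap{}^\kappa\theta$.

Let $\tau$ be a label of $A$ over $N$. Let $\tau'$ consist of the subsets of $\kappa$ that include $X(\bar p')$ for some family $\bar p'=\langle p'_x:x\in A'\rangle$ with root in $g$, such that $A'\in\tau$ and $(f_i(x),k_i)\in p'_x$ for all $x\in A'$ and $i\in v$. Then $Z\in\tau'\in N[g]$.

Let $B\in\tau'\cap N[g]$. It has a witness $\bar p'\in N$, so $A\cap A'\in I^+$. Countably many functions from $N$ enumerate the domains of the $p'_x$. Hence, by the choice of $v$, $p_x\cup p'_x$ is a condition for all $x\in A\cap A'$ outside a set in $I$. These conditions form a family whose root is the union of the two roots, and so lies in $g$. Therefore $Z\cap B\in J^+$. $\square_{1.10}$

We finish by showing that 1.9 needs a large cardinal. The colouring in 1.12 is a variant of the one Todorcevic used for $\mathfrak b=\aleph_1$ in [To89].

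**1.11 Fact.** Let $\kappa\ge\aleph_2$ be regular.

1) (Todorcevic [To87], building on work of Jensen.) If $\kappa$ is not weakly compact in the constructible universe, then $\square(\kappa)$ holds.

2) (Lambie-Hanson and Lücke [LL18]; see also [LR23].) If $\square(\kappa)$ holds, then there is $\rho:[\kappa]^2\to\omega$ which is unbounded on $[X]^2$ for every cofinal $X\subseteq\kappa$, and such that for $\alpha<\beta<\gamma$,

$$\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\},\qquad\rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}.$$

**1.12 Claim.** If $\kappa=\mathfrak b$ and there is a function $\rho$ as in 1.11(2), then $\kappa\not\to(\kappa,\omega+2)^2$.

*Proof.* The two inequalities give:

$(\ast)$ If $\alpha<\beta<\gamma$ and $\rho(\alpha,\beta)>\rho(\beta,\gamma)$, then $\rho(\alpha,\gamma)=\rho(\alpha,\beta)$.

Let $\langle f_\alpha:\alpha<\kappa\rangle$ be a $<^*$-increasing unbounded sequence of strictly increasing members of ${}^\omega\omega$. Let $\Delta(\alpha,\beta)$ be the first place where $f_\alpha$ and $f_\beta$ differ. Give the pair $\alpha<\beta$ colour $1$ if

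$$f_\alpha(\Delta(\alpha,\beta))\le\rho(\alpha,\beta)\le f_\beta(\Delta(\alpha,\beta)),$$

and colour $0$ otherwise.

Suppose that $\alpha_0<\alpha_1<\dots<\beta<\gamma$ is homogeneous in colour $1$. We first show that the numbers $\rho(\alpha_n,\beta)$ are unbounded. If they were all at most $m$, then for $n<k$ we would have

$$\Delta(\alpha_n,\alpha_k)\le f_{\alpha_n}(\Delta(\alpha_n,\alpha_k))\le\rho(\alpha_n,\alpha_k)\le m.$$

The functions $\min(f_{\alpha_n},m+1){\restriction}(m+1)$ would then be pairwise distinct, but there are only finitely many such functions.

Let $d=\Delta(\beta,\gamma)$, and choose $n$ with $\rho(\alpha_n,\beta)>\max\{\rho(\beta,\gamma),f_\beta(d),f_\gamma(d)\}$. By $(\ast)$, $\rho(\alpha_n,\gamma)=\rho(\alpha_n,\beta)$. Both pairs have colour $1$, so $\Delta(\alpha_n,\beta)>d$ and $\Delta(\alpha_n,\gamma)>d$. Hence $f_\beta(d)=f_{\alpha_n}(d)=f_\gamma(d)$, a contradiction.

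Now let $X\subseteq\kappa$ be cofinal. We find a pair of colour $1$ in $X$. For $t\in{}^{\omega>}\omega$ let $X_t=\{\alpha\in X:t\subseteq f_\alpha\}$. After removing a bounded set, we may assume that each $X_t$ is empty or cofinal. Choose $\delta<\kappa$ such that $\rho$ is unbounded on $[X_t\cap\delta]^2$ for every nonempty $X_t$. By the second inequality, $\rho(\cdot,\delta)$ is unbounded on each such $X_t\cap\delta$.

Choose $m$ and a cofinal $Y\subseteq X\setminus(\delta+1)$ with $\rho(\delta,\beta)=m$ for all $\beta\in Y$. The family $\{f_\beta:\beta\in Y\}$ is unbounded, so there is a least $n$ for which $\{f_\beta(n):\beta\in Y\}$ is infinite. Then $\{f_\beta(n):\beta\in Y\cap X_t\}$ is infinite for some $t\in{}^n\omega$.

Fix $k$ with $X_{t^\frown\langle k\rangle}\ne\emptyset$. Choose $\alpha\in X_{t^\frown\langle k\rangle}\cap\delta$ with $\rho(\alpha,\delta)>\max\{m,k\}$, and then $\beta\in Y\cap X_t$ with $f_\beta(n)>\rho(\alpha,\delta)$. We have $\Delta(\alpha,\beta)=n$, and $\rho(\alpha,\beta)=\rho(\alpha,\delta)$ by $(\ast)$. So $\{\alpha,\beta\}$ has colour $1$. $\square_{1.12}$

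**1.13 Conclusion.** If $\mathfrak b=\aleph_2$ and $\omega_2\to(\omega_2,\omega+2)^2$, then $\omega_2$ is weakly compact in the constructible universe.

*Proof.* By 1.11 and 1.12. $\square_{1.13}$

## REFERENCES

[Ab83] U. Abraham, Aronszajn trees on $\aleph_2$ and $\aleph_3$, *Ann. Pure Appl. Logic* 24 (1983).

[CZ15] D. Chodounský and J. Zapletal, Why Y-c.c., *Ann. Pure Appl. Logic* 166 (2015).

[ER56] P. Erdős and R. Rado, A partition calculus in set theory, *Bull. Amer. Math. Soc.* 62 (1956).

[Ha60] A. Hajnal, Some results and problems on set theory, *Acta Math. Acad. Sci. Hungar.* 11 (1960).

[La75] R. Laver, Partition relations for uncountable cardinals $\le2^{\aleph_0}$, in *Infinite and Finite Sets (Keszthely, 1973)*, North-Holland, 1975.

[LL18] C. Lambie-Hanson and P. Lücke, Squares, ascent paths, and chain conditions, *J. Symbolic Logic* 83 (2018).

[LR23] C. Lambie-Hanson and A. Rinot, Knaster and friends III: Subadditive colorings, *J. Symbolic Logic* 88 (2023).

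[Mi72] W. Mitchell, Aronszajn trees and the independence of the transfer property, *Ann. Math. Logic* 5 (1972).

[Mi06] W. Mitchell, On the Hamkins approximation property, *Ann. Pure Appl. Logic* 144 (2006).

[RT18] D. Raghavan and S. Todorcevic, Suslin trees, the bounding number, and partition relations, *Israel J. Math.* 225 (2018).

[Sh546] S. Shelah, Was Sierpiński right? IV, *J. Symbolic Logic* 65 (2000).

[Sh1258] S. Shelah, Consistency of square bracket partition relation, arXiv:2601.02923.

[Si33] W. Sierpiński, Sur un problème de la théorie des relations, *Ann. Scuola Norm. Sup. Pisa* 2 (1933).

[To83] S. Todorcevic, Forcing positive partition relations, *Trans. Amer. Math. Soc.* 280 (1983).

[To86] S. Todorcevic, Reals and positive partition relations, in *Logic, Methodology and Philosophy of Science VII*, North-Holland, 1986.

[To87] S. Todorcevic, Partitioning pairs of countable ordinals, *Acta Math.* 159 (1987).

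[To89] S. Todorcevic, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.
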